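\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\Pl}{\mathbb P^1}
\newcommand{\p}{\mathfrak p}
\newcommand{\X}{\mathcal X}
\newcommand{\Y}{\mathcal Y}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spec}{Spec}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}

\title[The $p$-curvature conjecture and isomonodromy]{The $p$-curvature conjecture, isomonodromy, and parameterized linear differential equations}
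\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{12H05, 12H25, 34M56}
\keywords{$p$-curvature, isomonodromy, Galois groups}

\begin{document}

\begin{abstract}
We prove the Grothendieck--Katz $p$-curvature conjecture for equations of any order on the projective line that have two arbitrary singular points and any number of further singular points, in generic position, with pseudo-reflection monodromy. We also show that an irreducible family of this kind, or an irreducible Fuchsian family with fixed singular points, is isomonodromic if and only if it is so modulo almost all primes.
\end{abstract}

\maketitle

\section{Introduction}

The Grothendieck--Katz conjecture predicts that all solutions of a linear differential equation are algebraic if its $p$-curvatures vanish for almost all primes $p$. It is equivalent to an arithmetic description of the differential Galois group \cite{Katz82}. It is known for Gauss--Manin connections \cite{Katz72}, for virtually solvable groups \cite{Chud,Bost,Andre}, and for rigid equations on the projective line \cite{Katz96}. The last class contains the hypergeometric equations of \cite{BH}. Some non-rigid cases are treated in \cite{DR} and, more recently, in \cite{EG}.

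An equation with transcendental coefficients belongs to a family, and so it also has a parameterized Galois group in the sense of Cassidy and Singer \cite{CS}. Ovchinnikov \cite{Ov} recovers this group from the differential module and its prolongations. The first thing that the group records is whether the first prolongation splits, that is, whether the family is isomonodromic. We show here that, for two large classes of families, the $p$-curvatures decide this question (Theorem~\ref{thmB}). We use this to prove the $p$-curvature conjecture for one of the two classes (Theorem~\ref{thmA}). It contains all systems
\begin{equation}\label{system}
\frac{dY}{dx}=\left(\frac{A_0}{x}+\sum_{i=1}^n\frac{A_i}{x-a_i}\right)Y,\qquad \rank A_1,\ldots,\rank A_n\le1,
\end{equation}
for which $a_2/a_1,\ldots,a_n/a_1$ are algebraically independent. The matrices $A_i$ are otherwise arbitrary complex matrices of any size $r$. The hypergeometric case is $n=1$. In general these systems are far from rigid: they have $2(r-1)(n-1)$ accessory parameters.

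The closest earlier work is that of Shankar \cite{Shankar} and of Patel, Shankar, and Whang \cite{PSW}. The first paper shows that, on a generic curve, vanishing of the $p$-curvatures forces finite monodromy along simple closed curves. The second proves the conjecture in rank two on generic curves. It also shows that a family of connections on projective varieties with vanishing $p$-curvatures is isomonodromic, conditionally on a semisimplicity conjecture. In genus zero, our Theorem~\ref{thmA} extends their rank two theorem to every rank, and Theorem~\ref{thmB} is unconditional.

From these two papers we take the idea of degenerating the curve, together with the case of vanishing $p$-curvature in Section~\ref{Degenerations}. For Theorem~\ref{thmB} we have to degenerate under a much weaker hypothesis, and we do so by applying the theorem of the Chudnovskys, Bost, and Andr\'e to a spectral curve. The passage from simple closed curves to the whole monodromy group in \cite{PSW} rests on trace identities for $\mathrm{SL}_2$ and on the hyperbolic plane. We replace these by an argument with principal minors, related to one in \cite{LS}, and by a harmonic map argument that goes back to Lasell and Ramachandran \cite{LR}. For fixed singular points and nilpotent $p$-curvatures, the conclusion of Theorem~\ref{thmB} is close to the properness of the $p$-Hitchin map \cite{LP}.

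Section~\ref{Basics} fixes the terminology and states the two theorems. Section~\ref{Degenerations} contains the arithmetic part of the argument, and Section~\ref{Groups} contains two results on linear groups. The theorems are proved in Section~\ref{Main}. In Section~\ref{Applications} we apply them to algebraic solutions, to globally nilpotent equations, and to parameterized Galois groups.

\section{Basic Definitions}\label{Basics}

\subsection{Singular points}
Let $k$ be a field of characteristic zero. A differential module $M$ of rank $r$ over $k(x)$ is a system $\partial_xY=AY$, taken up to a change of basis. It is \emph{Fuchsian} if it is regular singular at every point of $\Pl(\bar k)$. By the cyclic vector lemma and the criterion of Fuchs \cite{PS}, it is then given by an operator $L=\partial_x^r+b_1\partial_x^{r-1}+\dots+b_r$ with
\begin{equation}\label{Fuchs}
\ord_a b_l\ge-l\quad(a\in\bar k),\qquad \ord_\infty b_l\ge l .
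\end{equation}
The \emph{defect} $d(a)$ of $M$ at $a$ is $r$ minus the dimension of the space of formal Laurent series solutions at $a$. It does not change when $k$ is extended. For $k=\C$ it equals $\rank(g-1)$, where $g$ is the local monodromy. We put $S(M)=\{a\mid d(a)>0\}$. Thus apparent singularities are not counted.

\begin{definition}
A Fuchsian module $M$ is \emph{of generic reflection type} over a subfield $k_0\subset k$ if
$$S(M)\subset\{0,\infty,a_1,\ldots,a_n\},\qquad d(a_1),\ldots,d(a_n)\le1,$$
where $a_i\in\bar k^*$ and $a_2/a_1,\ldots,a_n/a_1$ are algebraically independent over $k_0$.
\end{definition}

\subsection{Families}
Let $T$ be a smooth connected affine complex variety and $K=\C(T)$. A \emph{family} is a Fuchsian module $M$ over $K(x)$. We freely replace $T$ by a dense open subset or by a finite \'etale cover. So we may assume that the poles of the $b_l$ and the points of $S(M)$ lie on finitely many disjoint sections of $\Pl\times T\to T$. Each $\tau\in T$ then gives a Fuchsian module $M_\tau$ over $\C(x)$.

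Along each section, the defect of $M_\tau$ is at most that of $M$. Indeed, equality holds when $\tau$ is generic over a countable field of definition, such points are dense, and $\rank(g-1)\le d$ is a closed condition. Hence the monodromy of $M_\tau$ is a representation $\rho_\tau$ of $\pi_1(P_\tau)$, where $P_\tau$ is the sphere punctured at the values of $S(M)$. For generic reflection type we puncture at all of $0,\infty,a_1(\tau),\ldots,a_n(\tau)$. A loop $\gamma$ can be carried along paths in $T$, and $\tr\rho_\tau(\gamma)$ is a holomorphic function on the universal cover $\widetilde T$.

\begin{definition}
$M$ is \emph{isomonodromic} if, for every derivation $\partial$ of $K/\C$, there is a matrix $B$ over $K(x)$ such that
\begin{equation}\label{iso}
\partial A=\partial_xB-[A,B].
\end{equation}
\end{definition}

This says that the first prolongation of $M$ in every direction splits. The same definition makes sense in characteristic $p$.

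\subsection{The $p$-curvature}
Choose a finitely generated ring $R\subset\C$ over which all data are defined. The words \emph{for almost all $\p$} mean: for all closed points $\p$ of a non-empty open subset of $\Spec R$. We enlarge $R$ when necessary. Let $\kappa$ be the residue field at $\p$, and let $p>r+1$ be its characteristic. The \emph{$p$-curvature} is the matrix
$$\psi=D^p,\qquad D=\partial_x-A,$$
over $\kappa(T)(x)$. We consider two conditions:
\begin{itemize}
\item[(V)] $\psi=0$ for almost all $\p$;
\item[(P)] for almost all $\p$, the coefficients of the characteristic polynomial of $\psi$ are $p$-th powers in $\kappa(T)(x)$.
\end{itemize}
When $T$ is a point, (V) is the hypothesis of the Grothendieck--Katz conjecture. It passes to subquotients. Since $\psi$ commutes with $D$, every matrix $H$ satisfies
\begin{equation}\label{trace}
\tr\bigl(\psi^m[D,H]\bigr)=\partial_x\tr(\psi^mH).
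\end{equation}
In particular $\partial_x\tr\psi^m=0$. So (P) says that all derivations of $\kappa(T)$ kill all the traces $\tr\psi^m$. Both conditions are preserved by pulling back along a morphism to $T$. They are also preserved by a substitution $z=(x-c)/s$ with $c,s\in K$, which multiplies $\psi$ by $s^p$.

We use the following known results on modules over $\C(x)$.
\begin{itemize}
\item[(K1)] If $\psi$ is nilpotent for almost all $\p$, then the module is Fuchsian and the eigenvalues of its local monodromies are roots of unity. Under (V), the local monodromies have finite order \cite[Theorem 13.0]{Katz70}.
\item[(K2)] An irreducible rigid Fuchsian module satisfying (V) has finite monodromy \cite[Theorem 9.4.1]{Katz96}. By Levelt's theorem \cite[Section 3]{BH}, this applies if $S(M)\subset\{0,1,\infty\}$ and $d(1)\le1$.
\item[(A)] A Fuchsian module satisfying (V) whose monodromy group is virtually solvable has finite monodromy. The same holds over the function field of any complex curve \cite{Andre}; see also \cite{Chud,Bost}.
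\end{itemize}

The two results of the paper are the following.

\begin{theorem}\label{thmA}
Let $M$ be a module over $\C(x)$ of generic reflection type over $\Q$. If $M$ satisfies {\rm(V)}, then its monodromy group is finite, and so all its solutions are algebraic.
\end{theorem}

\begin{theorem}\label{thmB}
Let $M$ be a family that is irreducible over $\bar K(x)$. Assume that
\begin{itemize}
\item[(a)] $S(M)\subset\Pl(\C)$, or
\item[(b)] $M$ is of generic reflection type over $\C$.
\end{itemize}
Then the following are equivalent:
\begin{enumerate}
\item $M$ is isomonodromic;
\item the reduction of $M$ modulo $\p$ is isomonodromic for almost all $\p$;
\item $M$ satisfies {\rm(P)}.
\end{enumerate}
\end{theorem}

\section{Degenerations of a family}\label{Degenerations}

\subsection{Existence of limits}
Let $Z\to T$ be a morphism from a smooth connected curve, $F=\C(Z)$, and $v$ a place of $F$. We pull $L$ back to $F(x)$, extend $v$ to $\bar F$, and write $v$ also for the Gauss valuation on $\bar F(z)$. For $c\in\bar F$ and $s\in\bar F^*$, the substitution $z=(x-c)/s$ turns $L$ into the monic operator with coefficients
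$$b_l^{c,s}(z)=s^lb_l(c+sz).$$
Once $c$ and $s$ are fixed, we enlarge $F$ to contain them, choose a uniformizer $q\in F$, and normalize $v(q)=1$. We put $\delta=q\,\partial/\partial q$, with $\delta z=0$.

\begin{proposition}\label{limits}
If $M$ satisfies {\rm(P)}, then $v(b_l^{c,s})\ge0$ for all $l,c,s$. The reductions of the $b_l^{c,s}$ modulo $q$ satisfy~\eqref{Fuchs}.
\end{proposition}

\begin{proof}
We may assume that some $b_l$ is non-zero. Put
$$\nu(c,s)=\max_l\bigl(-v(b_l^{c,s})/l\bigr).$$
This number depends only on the disc $\{v(x-c)\ge v(s)\}$.

The function $\nu$ attains a maximum. Indeed, if a disc contains no pole of the $b_l$, then enlarging it until it contains one does not decrease $\nu$. So we may take $c$ to be one of the finitely many poles. Then $\nu$ is a piecewise affine function of $v(s)\in\Q$ with finitely many pieces, and it is bounded above by~\eqref{Fuchs}.

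Next, let $\beta_l\in\C(z)$ be the leading coefficient of a non-zero $b_l^{c,s}$ in its expansion in $q$. If $z_0\in\C$ and $v(u)=\varepsilon>0$ is small, then
\begin{equation}\label{slopes}
\begin{aligned}
v\bigl(b_l^{c+sz_0,\,su}\bigr)&=v(b_l^{c,s})+\varepsilon\,(\ord_{z_0}\beta_l+l),\\
v\bigl(b_l^{c,\,s/u}\bigr)&=v(b_l^{c,s})+\varepsilon\,(\ord_\infty\beta_l-l).
\end{aligned}
\end{equation}
Hence $\beta_l$ satisfies~\eqref{Fuchs} whenever $-v(b_l^{c,s})/l$ equals the maximum of $\nu$. In particular, the second assertion follows from the first.

Suppose that the maximum $\nu=\nu(c,s)$ is positive. After a ramified extension of $F$ it is an integer. In the basis $y,q^\nu y',q^{2\nu}y'',\ldots$ the equation reads $\partial_zY=WY$, where
$$W=q^{-\nu}\bigl(W_0+O(q)\bigr).$$
Here $W_0$ is the companion matrix of $\lambda^r+\sum\beta_l\lambda^{r-l}$, the sum being over those $l$ for which $v(b_l^{c,s})=-l\nu$. Let $\lambda_1,\ldots,\lambda_e$ be the distinct roots of this polynomial, with multiplicities $\mu_i$. They are meromorphic functions on a compact Riemann surface, and they are not all zero. Since the $\beta_l$ satisfy~\eqref{Fuchs}, each form $\lambda_i\,dz$ has at most simple poles.

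Now reduce modulo $\p$, with $D=\partial_z-W$. Expanding $D^p$ gives
$$\psi=-q^{-p\nu}\bigl(W_0^p+O(q)\bigr),\qquad 
\delta\psi=-\sum_{i=0}^{p-1}D^i(\delta W)D^{p-1-i}=-(\ad D)^{p-1}(\delta W).$$
By (P) and~\eqref{trace}, for $0\le m<r$ we have
$$0=\delta\tr\psi^{m+1}=-(m+1)\,\partial_z^{p-1}\tr(\psi^m\,\delta W).$$
We may assume that $p\nmid\nu$. The coefficient of $q^{-(pm+1)\nu}$ then gives
$$0=\partial_z^{p-1}\tr W_0^{pm+1}=\sum_i\mu_i\,\lambda_i^{pm}\,\partial_z^{p-1}\lambda_i .$$
For almost all $\p$ the $\lambda_i^p$ are distinct. So the Vandermonde determinant shows that $\partial_z^{p-1}\lambda_i=0$ for each $i$.

This means that the system $y_1'=\lambda_iy_2$, $y_2'=0$ satisfies (V). Its monodromy is unipotent, and hence trivial by (A). So $\lambda_i\,dz$ has neither residues nor periods. As its poles are at most simple, it is the differential of a holomorphic function on a compact surface. Thus every $\lambda_i$ is zero, a contradiction.
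\end{proof}

\subsection{Monodromy near a limit}
Assume (P) and fix $c$ and $s$. By Proposition~\ref{limits}, the companion system in the variable $z$ has the form
$$\partial_zY=(W_0+qW_1+\cdots)Y,\qquad W_i\in M_r(\C(z)).$$
Its matrix is holomorphic near $(z,0)$ for all $z$ outside a finite set $\Sigma\subset\Pl$, which we take to contain $0$ and $\infty$. So every loop $\gamma$ in $\Pl\setminus\Sigma$ has a monodromy matrix $G_\gamma(q)$ that is holomorphic at $q=0$.

We write $M/q^N$ for the system taken modulo $q^N$. It plays the role of a prolongation of $M$ at $v$. As a module over $\C(z)$, it is an iterated extension of the \emph{limit} $M/q$, and so it is Fuchsian. Its monodromy along $\gamma$ is $G_\gamma(q)$ modulo $q^N$.

\begin{proposition}\label{cycle}
Assume {\rm(P)}, and let $\gamma$ be a small circle around $z=0$. Then the characteristic polynomial of $G_\gamma(q)$ does not depend on $q$.
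\end{proposition}

\begin{proof}
Fix $N$ and put $R_N=\C[q]/(q^N)$. Choose $\Lambda\in M_r(R_N)$ with $e^{2\pi i\Lambda}\equiv G_\gamma(q)$. If $Y$ is the corresponding fundamental matrix of $M/q^N$, then $Yz^{-\Lambda}$ and its inverse are meromorphic at $0$. We approximate $Yz^{-\Lambda}$ to high order by a Laurent polynomial. This gives a basis over $R_N\otimes\C(z)$ in which the matrix of the system is $\Lambda/z$ plus a matrix regular at $0$.

Modulo $\p$ we have $z^pD^p=(zD)^p-zD$. Hence $z^p\psi$ takes the value $\Lambda-\Lambda^p$ at $z=0$. By (P),
\begin{equation}\label{residue}
\delta\tr(\Lambda-\Lambda^p)^m\equiv0\pmod\p\qquad(m\ge1).
\end{equation}

Let $\Lambda=\Lambda_s+U$ be the Jordan decomposition of $\Lambda$ as a $\C$-linear map. Both terms are polynomials in $\Lambda$, so they are $R_N$-linear. Enlarge $R$ to contain the eigenvalues $\alpha_j$ of $\Lambda_s$ and the coefficients of its spectral projectors. By Chebotarev's theorem, the points $\p$ with $\kappa=\F_p$ and $p>rN$ are Zariski dense in $\Spec R$. At such a point $\Lambda_s^p=\Lambda_s$ and $U^p=0$, so $\Lambda-\Lambda^p=U$. The element $\tr U^m\in R_N$ has no constant term, and by~\eqref{residue} it vanishes modulo $\p$. By density it is zero. So the characteristic polynomial of $U$ over $R_N$ is $X^r$.

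The $\alpha_j$-eigenspace of $\Lambda_s$ is a free $R_N$-module, say of rank $r_j$. Let $U_j$ be the restriction of $U$ to it, with characteristic polynomial $\chi_j$. Then $\prod\chi_j=X^r$. Over a field, this equation forces $\chi_j=X^{r_j}$. By the Nullstellensatz there is an integer $h$, depending only on $r$, such that the $h$-th power of every non-leading coefficient of $\chi_j$ vanishes in $R_N$. These coefficients, and therefore all $\tr U_j^l$ with $l\ge1$, are divisible by $q^{\lceil N/h\rceil}$. It follows that
$$\tr G_\gamma(q)^m\equiv\sum_je^{2\pi im\alpha_j}\tr e^{2\pi imU_j}\equiv\sum_jr_je^{2\pi im\alpha_j}\pmod{q^{\lceil N/h\rceil}}.$$
Letting $N\to\infty$, we see that $\tr G_\gamma(q)^m$ is constant for every $m$.
\end{proof}

\begin{lemma}[cf.\ \cite{Shankar,PSW}]\label{finite}
Assume {\rm(V)}, and let $q$ be small.
\begin{enumerate}
\item If $\gamma$ is a small circle around $z=0$, then $G_\gamma(q)$ has finite order.
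\item If every composition factor of $M/q$ has finite monodromy, then the matrices $G_\gamma(q)$, $\gamma\in\pi_1(\Pl\setminus\Sigma)$, form a finite group.
\end{enumerate}
\end{lemma}

\begin{proof}
Each $M/q^N$ satisfies (V). In the first case, its monodromy along $\gamma$ has finite order by (K1). In the second case, its monodromy group is virtually unipotent, and hence finite by (A). The kernel of $\GL_r(\C[q]/(q^N))\to\GL_r(\C)$ is torsion-free. So, in both cases, a loop of the group in question that is trivial for $M/q$ is trivial for every $M/q^N$. Its monodromy is then identically $1$.
\end{proof}

\subsection{Simple closed curves}
Let $\Conf$ be the variety of $n$-tuples of distinct points of $\C^*$. For a family of generic reflection type over $\C$, we replace $T$ by $T\times\C^*$ and use the new parameter to rescale $x$. This affects neither (V), nor (P), nor the monodromy. After this change, the morphism $a=(a_1,\ldots,a_n):T\to\Conf$ is dominant.

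\begin{proposition}\label{curves}
Let $M$ be a family of generic reflection type over $\C$ satisfying {\rm(P)}, and let $\gamma$ be a simple closed curve in $P_\tau$. Then the characteristic polynomial of $\rho_\tau(\gamma)$ is constant on $\widetilde T$. If $\psi$ is nilpotent for almost all $\p$, its roots are roots of unity. Under {\rm(V)}, the matrix $\rho_\tau(\gamma)$ has finite order at some point of $\widetilde T$.
\end{proposition}

\begin{proof}
Let $f$ be a coefficient of this polynomial. At a general point of $T$, every subspace of the tangent space that is complementary to the fiber of $a$ is tangent to a smooth subvariety \'etale over $\Conf$. These subspaces span the tangent space. So we may assume that $a$ is \'etale. After shrinking $T$, it is a finite cover of a Zariski open set $\Omega\subset\Conf$.

Some isotopy of $\C$ that fixes $0$ carries $\gamma$ to a round circle with center $c$, where $c=0$ if $\gamma$ encloses $0$. This isotopy defines a path in $\Conf$. We can perturb the path into $\Omega$ and lift it to $T$. By analytic continuation, it suffices to show that $df=0$ at every point $\tau$ at which $\gamma$ is such a circle.

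Put $t=a(\tau)$. For a small vector $w\in\C^n$, define a curve $t(u)$ by
$$t_i(u)=\begin{cases}c+u\bigl(t_i+(1-u)w_i-c\bigr)&\text{if $t_i$ is inside $\gamma$,}\\ t_i+(1-u)w_i&\text{if $t_i$ is outside $\gamma$.}\end{cases}$$
For $u\ne0$ close to the segment $[0,1]$, we have $t(u)\in\Conf$, and no point $t_i(u)$ meets $\gamma$. Let $Z\to T$ be the lift of this curve through $\tau$. Choose a path from $u=1$ to $u=0$, close to the segment, that avoids the finitely many $u\neq0$ with $t(u)\notin\Omega$. Its lift ends at a place $v$ of $\C(Z)$.

As $u\to0$, the points inside $\gamma$ tend to $c$ and the others stay outside. So, near $v$, the curve $\gamma$ is homotopic to a fixed small circle around $z=0$, where $z=x-c$. By Proposition~\ref{cycle}, $f$ is constant on $Z$ near $v$, and hence along the path back to $\tau$. The tangent vector $t'(1)$ equals $w_0-w$, with $w_0$ independent of $w$. These vectors span $\C^n$, so $df=0$ at $\tau$.

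The last two assertions follow from (K1) applied to the limit at $v$, and from Lemma~\ref{finite}(1).
\end{proof}

\section{Monodromy groups}\label{Groups}

\subsection{Traces}
We first show that, in the presence of pseudo-reflections, simple closed curves control all traces.

\begin{lemma}\label{minors}
Let $\Psi$ be a square matrix over a field with a valuation $v$. If all principal minors of $\Psi$ have non-negative valuation, then so do all products $\Psi_{i_1i_2}\Psi_{i_2i_3}\cdots\Psi_{i_li_1}$.
\end{lemma}

\begin{proof}
Give the edge $i\to j$ the weight $v(\Psi_{ij})$. A closed walk is a union of cycles, so it suffices to treat cycles. Let $\mu$ be the least mean weight of a cycle, and suppose that $\mu<0$. Among the cycles of mean weight $\mu$, choose one of least length $l$, with vertex set $I$. Every term of the principal minor on $I$ has valuation at least $l\mu$. By the choice of $l$, equality holds only for $l$-cycles of mean weight $\mu$.

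Suppose that there are two such cycles on $I$. Some edge of the second is a chord of the first, so their union contains a shorter cycle. Remove this shorter cycle from the union, counting edges with multiplicity. What remains is a union of cycles, each of mean weight at least $\mu$. So the shorter cycle has mean weight at most $\mu$, contrary to the choice of $l$.

Thus exactly one term has valuation $l\mu$. The minor then has valuation $l\mu<0$, a contradiction.
\end{proof}

\begin{proposition}\label{integral}
Let $g_0,\ldots,g_n$ be invertible $r\times r$ matrices over a field $E$, with $\rank(g_i-1)\le1$ for $i\ge1$. For $I\subset\{1,\ldots,n\}$, let $g_I$ be the product of the $g_i$, $i\in I$, in increasing order. Let $\mathcal A\subset E$ be a subring that contains the coefficients of the characteristic polynomials of all $g_0g_I$ and the inverses of their determinants. Then every trace in the group $\langle g_0,\ldots,g_n\rangle$ is integral over $\mathcal A$.
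\end{proposition}

\begin{proof}
It suffices to show that the traces lie in every valuation ring $\mathcal O\supset\mathcal A$ of $E$. Extend its valuation $v$ to the Gauss valuation of $E(z)$. Write $g_i=1+e_if_i$, with a column $e_i$ and a row $f_i$. Define $n\times n$ matrices $N$ and $\Psi$ by
$$N_{ij}=\begin{cases}f_ie_j,&i<j,\\0,&i\ge j,\end{cases}\qquad\Psi_{ij}=N_{ij}+f_i(z-g_0)^{-1}g_0e_j .$$
Let $N_I$ and $\Psi_I$ be the principal submatrices on $I$. Let $e_I$ and $f_I$ be the matrices formed by the columns $e_i$ and the rows $f_i$, $i\in I$. Multiplying out gives $g_I=1+e_I(1-N_I)^{-1}f_I$. Since $\det(1-N_I)=1$, we obtain
$$\det(z-g_0g_I)=\det(z-g_0)\,\det(1-\Psi_I).$$
So the principal minors of $1-\Psi$ have non-negative valuation. By inclusion and exclusion, the same is true for $\Psi$, and Lemma~\ref{minors} applies.

The denominator $\det(z-g_0)$ is monic, has coefficients in $\mathcal O$, and has a unit as constant term. Therefore, in the expansions of $\Psi_{ij}$ at $z=\infty$ and at $z=0$, every coefficient has valuation at least $v(\Psi_{ij})$. These expansions are
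$$N_{ij}+\sum_{m\ge1}(f_ig_0^me_j)\,z^{-m}\qquad\text{and}\qquad N_{ij}-\sum_{m\ge0}(f_ig_0^{-m}e_j)\,z^m .$$
Hence $v(f_ig_0^me_j)\ge v(\Psi_{ij})$ for all $m\in\Z$. For $m=0$ we use the first expansion if $i<j$, and the second otherwise. By Lemma~\ref{minors}, all products
\begin{equation}\label{products}
(f_{i_1}g_0^{m_1}e_{i_2})(f_{i_2}g_0^{m_2}e_{i_3})\cdots(f_{i_l}g_0^{m_l}e_{i_1})
\end{equation}
lie in $\mathcal O$.

Finally, $\det g_i$ is a unit of $\mathcal O$, and $g_i^{-1}=1-e_if_i/\det g_i$. So the trace of any word in the generators is an $\mathcal O$-linear combination of the products~\eqref{products} and of the traces $\tr g_0^m\in\mathcal O$.
\end{proof}

\subsection{Unitarity}
Let $Z$ be a smooth affine curve with a morphism to $\Conf$. Let $\X\to Z$ be the corresponding family of punctured spheres, with fiber $P$. Over the completion $\bar Z$, the family has a semistable model $\Y\to\bar Z$. This is a smooth projective surface with reduced nodal fibers, in which $\Y\setminus\X$ is a divisor with normal crossings. The vanishing cycles of a fiber of $\Y$ cut a nearby fiber $P$ into \emph{pieces}, one for each component.

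\begin{proposition}\label{unitary}
Let $\rho:\pi_1(P)\to\GL_r(\C)$ be irreducible. Assume that
\begin{enumerate}
\item the isomorphism class of $\rho$ is fixed by $\pi_1(Z)$;
\item every simple closed curve has an image of finite order;
\item for some fiber $\Y_0$ of $\Y$, the restriction of $\rho$ to each piece has finite image.
\end{enumerate}
Then the image of $\rho$ is relatively compact.
\end{proposition}

\begin{proof}
The group $\pi_1(P)$ is normal in $\pi_1(\X)$, with quotient $\pi_1(Z)$. By (1) and Schur's lemma, the projective representation defined by $\rho$ extends to
$$\tilde\rho:\pi_1(\X)\to\PGL_r(\C)\subset\GL(\End\C^r).$$
Its image has reductive Zariski closure, because $\rho$ is irreducible.

We claim that the meridian of every component of $\Y\setminus\X$ has an image of finite order. For the sections this follows from (2). Let $\mu$ be the meridian of a component $E$ of a fiber, based in the corresponding piece. Conjugation by $\mu$ acts on $\pi_1(P)$ as the product of the Dehn twists along the vanishing cycles. So $\mu^e$ changes a loop by inserting conjugates of $(\pm e)$-th powers of vanishing cycles. By (2), these have trivial image for a suitable $e\geq1$. Then $\tilde\rho(\mu)^e$ centralizes $\rho$, and so it is trivial.

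Let $U_E$ be a small tubular neighborhood of $E$. The group $\pi_1(U_E\cap\X)$ is generated by the group of the piece and by $\mu$, which commutes with it. For $E\subset\Y_0$, it therefore has finite image, by (3).

By Selberg's lemma there is a connected finite \'etale cover $\X'\to\X$ on which the image of $\tilde\rho$ is torsion-free. Let $\Y'$ be a smooth projective completion of $\X'$ that maps to $\Y$. The local fundamental group of $\X$ at a point of $\Y\setminus\X$ is generated by at most two commuting meridians, so it has finite image. Hence all local monodromies of $\tilde\rho$ along $\Y'\setminus\X'$ are trivial. Thus $\tilde\rho$ defines a semisimple local system on $\Y'$. Each component $E'$ of the preimage of $\Y_0$ maps into some $E\subset\Y_0$. So the monodromy on the normalization of $E'$ is finite, and hence trivial.

By \cite{Corlette} and \cite[Section 1]{Simpson}, the local system carries a pluriharmonic metric. Let $\theta$ be its Higgs field. Both $\theta$ and $\theta^*$ are closed for the associated unitary connection, so
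$$\omega=i\tr(\theta\wedge\theta^*)$$
is a closed, non-negative $(1,1)$-form on $\Y'$. On the normalization of $E'$, the metric is a harmonic map from a compact curve to the symmetric space of Hermitian forms. This space has non-positive curvature, so the map is constant, and $\int_{E'}\omega=0$.

All fibers of $\Y'\to\bar Z$ are homologous. So $\omega$ has integral zero on a general fiber, and $\theta$ restricts to zero on it. The metric is therefore flat along this fiber. This shows that a subgroup of finite index in $\pi_1(P)$ has relatively compact image in $\PGL_r(\C)$. Finally, $\det\rho$ has finite image by (2).
\end{proof}

\section{Main theorems}\label{Main}

\begin{proposition}\label{constant}
Let $M$ be a family that satisfies {\rm(P)} and one of the hypotheses {\rm(a)}, {\rm(b)} of Theorem~\ref{thmB}. Then $\tr\rho_\tau(\gamma)$ is constant on $\widetilde T$ for every loop $\gamma$.
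\end{proposition}

\begin{proof}
In case (a), the surface $P_\tau$ does not depend on $\tau$. So $\tr\rho_\tau(\gamma)$ is a single-valued holomorphic function on $T$. Restrict it to a curve $Z\to T$, and let $v$ be a place of $\C(Z)$. Apply Proposition~\ref{limits} with $c=0$ and $s=1$. We can move $\gamma$ off the finite set $\Sigma$, so the function extends holomorphically to $v$. It is then holomorphic on a compact curve, and hence constant. As $Z$ is arbitrary, it is constant on $T$.

In case (b), choose standard generators $\gamma_0,\ldots,\gamma_n$ of $\pi_1(P_\tau)$ around the points $0,a_1,\ldots,a_n$. Every product $\gamma_0\gamma_{i_1}\cdots\gamma_{i_l}$ with $1\le i_1<\dots<i_l$ is represented by a simple closed curve. On a small polydisc in $T$, the matrices $g_i=\rho_\tau(\gamma_i)$ can be chosen holomorphic in $\tau$. By Proposition~\ref{curves}, we may apply Proposition~\ref{integral} to the field of meromorphic functions on the polydisc, with $\mathcal A=\C$. So all traces are algebraic over $\C$, that is, constant.
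\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmB}]
Reducing~\eqref{iso} modulo $\p$, for a basis of the derivations, shows that (1) implies (2). If~\eqref{iso} holds modulo $\p$, then $\partial-B$ commutes with $D$. Hence $\partial\psi=[B,\psi]$ and $\partial\tr\psi^m=0$. So (2) implies (3).

Assume (3). Let $k_0\subset\C$ be a countable algebraically closed field of definition. Let $\partial$ be a derivation of $k_0(T)/k_0$, and let $\tau\in T$ be generic over $k_0$. Then $M_\tau$ is a base change of an absolutely irreducible Fuchsian module, so $\rho_\tau$ is irreducible. By Proposition~\ref{constant}, the nearby representations have the same character, and so they are conjugate to $\rho_\tau$. We can therefore choose a fundamental matrix $Y$, holomorphic in the parameters near $\tau$, whose monodromy is constant.

The matrix $B=(\partial Y)Y^{-1}$, evaluated at $\tau$, is single-valued in $x$ and solves~\eqref{iso}. This equation defines an extension of Fuchsian modules, so $B$ is rational. Its finite poles lie among those of $A$. For a given bound on the orders of the poles, \eqref{iso} is a finite linear system over $k_0(T)$. It has a solution in the extension $\C$, and hence one in $k_0(T)$. Such derivations $\partial$ span all derivations of $K/\C$, and (1) follows.
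\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmA}]
The composition factors of $M$ satisfy the same hypotheses. If each of them has finite monodromy, then so does $M$, by (A). So we may assume that $M$ is irreducible. By (K2) we may also assume that $n\ge2$.

The coefficients of $M$ and the points $a_i$ lie in a finitely generated extension of $\bar\Q$. This extension is the function field of a variety $T$, and $M$ is the member, at a $\bar\Q$-generic complex point, of a family over $T$. The family is of generic reflection type over $\C$ and satisfies (V). By Proposition~\ref{constant}, all $\rho_\tau$ have the same character under transport along paths. So they are all isomorphic to the irreducible monodromy representation $\rho$ of $M$. In particular, the class of $\rho$ is fixed by $\pi_1(T)$.

By Proposition~\ref{curves}, every simple closed curve has finite order under $\rho$. Proposition~\ref{integral}, with $\mathcal A$ the ring of algebraic integers, now shows that all traces of $\rho$ are algebraic integers.

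Choose $t\in\Conf$ in an open set contained in the image of $T$. Choose an affine curve $Z\to T$ that dominates the curve $u\mapsto(u^nt_1,u^{n-1}t_2,\ldots,ut_n)$, and a place $v$ of $\C(Z)$ over $u=0$. Then
$$v(a_1)>v(a_2)>\dots>v(a_n).$$
The stable fiber at $v$ is a chain of $n$ projective lines. The $j$-th line has coordinate $z=x/a_j$ and special points $0,1,\infty$.

Consider the limit $M/q$ on the $j$-th line. For small $q$, a small circle around $z=1$ encloses no puncture other than $a_j$. A small circle around a point different from $0,1,\infty$ encloses no puncture at all. By continuity of the monodromy, the limit has $S(M/q)\subset\{0,1,\infty\}$ and $d(1)\le1$. It satisfies (V), so its composition factors have finite monodromy by (K2). By Lemma~\ref{finite}(2), $\rho$ has finite image on the $j$-th piece. The remaining pieces of the semistable fiber are annuli around vanishing cycles, and $\rho$ has finite image on them too.

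Thus $\rho$ satisfies the hypotheses of Proposition~\ref{unitary}. These hypotheses are preserved when an automorphism of $\C$ is applied to the entries of $\rho$. Hence all conjugates of all traces have absolute value at most $r$. The traces are algebraic integers in a finitely generated field, and so they lie in one number field. Therefore there are only finitely many of them. By Burnside's theorem, an irreducible linear group with finitely many traces is finite.
\end{proof}

\section{Applications}\label{Applications}

\subsection{Algebraic solutions}
At a simple pole whose residue has rank at most one, a system has at least $r-1$ independent holomorphic solutions. So Theorem~\ref{thmA} gives the statement announced in the introduction.

\begin{corollary}
If $a_2/a_1,\ldots,a_n/a_1$ are algebraically independent, then the $p$-curvature conjecture holds for every system~\eqref{system}. In particular, it holds for every Okubo system
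$$\bigl(x-\mathrm{diag}(a_1,\ldots,a_n)\bigr)Y'=BY,\qquad B\in M_n(\C).$$
\end{corollary}

The theorem also has a projective form.

\begin{corollary}
Let $M$ be a Fuchsian module over $\C(x)$, and let the $a_i$ be as above. Suppose that the local monodromy at each $a_i$ has an eigenspace of codimension at most one, and that it is scalar at all other points of $\C^*$. If $\psi$ is scalar for almost all $\p$, then the projective monodromy group of $M$ is finite.
\end{corollary}

\begin{proof}
Replacing $A$ by $A-\frac1r\tr A$ replaces $\psi$ by $\psi-\frac1r\tr\psi=0$. By (K1), the local monodromies then have finite order. Multiplying the solutions by a product of rational powers of linear polynomials preserves (V). A suitable such product makes the module of generic reflection type, and Theorem~\ref{thmA} applies.
\end{proof}

For $r=2$ the condition at the $a_i$ is automatic, and we recover the genus zero case of \cite{PSW}.

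\subsection{Globally nilpotent equations}
The Bombieri--Dwork conjecture predicts that an equation whose $p$-curvatures are nilpotent for almost all $\p$ comes from geometry. The next result confirms two consequences of this prediction.

\begin{corollary}
Let $M$ be an irreducible module over $\C(x)$ of generic reflection type over $\Q$, and let $\psi$ be nilpotent for almost all $\p$. Then the monodromy representation has a finite orbit under $\pi_1(\Conf)$, and its traces are algebraic integers.
\end{corollary}

\begin{proof}
Spread $M$ out to a family, as in the proof of Theorem~\ref{thmA}. The family satisfies (P). By Proposition~\ref{constant}, the monodromy is fixed by $\pi_1(T)$. The image of this group in $\pi_1(\Conf)$ has finite index, because $T\to\Conf$ is dominant. Integrality follows from Propositions~\ref{curves} and~\ref{integral}.
\end{proof}

\subsection{Parameterized Galois groups}
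Let $\dim T=1$, let $\partial$ be a non-zero derivation of $K/\C$, and let $\mathbf k$ be a differential closure of $(K,\partial)$. We write $G^\partial$ for the parameterized Galois group of $M$ over $\mathbf k(x)$, as in \cite{CS,Ov}.

\begin{corollary}
Let $M$ be as in Theorem~\ref{thmB}, and suppose that its usual differential Galois group $G$ over $\bar K(x)$ is connected and almost simple. If {\rm(P)} holds, then $G^\partial$ is conjugate to a group of constant matrices. Otherwise $G^\partial=G(\mathbf k)$, and the solutions of $M$ generate a field of $\partial$-transcendence degree $\dim G$.
\end{corollary}

\begin{proof}
The group $G^\partial$ is Zariski dense in $G$ \cite{CS}. By Cassidy's classification \cite{Cassidy}, it is either $G(\mathbf k)$ or conjugate to a group of constant matrices. The second case occurs if and only if~\eqref{iso} has a solution over $\mathbf k(x)$ \cite[Proposition 3.9]{CS}. By linear algebra, this is the same as having a solution over $K(x)$. Now apply Theorem~\ref{thmB}.
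\end{proof}

In Theorem~\ref{thmB}, infinitely many primes would not be enough.

\begin{example}
Let $f=x^3-x$, and consider the family
$$fy''+\tfrac12f'y'=t^2y .$$
It is irreducible and Fuchsian, with the fixed singular points $0,\pm1,\infty$. Its solutions are $\exp(\pm t\int f^{-1/2}dx)$, so it is not isomonodromic. The eigenvalues of $\psi$ are
$$\pm(t^p-h_pt)\,f^{-p/2},$$
where $h_p$ is the coefficient of $x^{p-1}$ in $f^{(p-1)/2}$. For $p\equiv3\pmod4$ we have $h_p=0$. So, for half of all primes, the coefficients of the characteristic polynomial of $\psi$ are $p$-th powers.
\end{example}

\section{Conclusions}

For the families considered here, the characteristic polynomials of the $p$-curvatures determine whether the first prolongation splits. When the $p$-curvatures vanish and the family is of generic reflection type, the resulting constancy of the monodromy reduces the Grothendieck--Katz conjecture to its hypergeometric case.

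We have not proved the conjecture in general. The proof of Theorem~\ref{thmA} needs the algebraic independence of the ratios $a_i/a_1$ in order to contract every simple closed curve. We also do not know whether Theorem~\ref{thmB} holds for arbitrary Fuchsian families with moving singular points.

\end{document}
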